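\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\one{\mathbf 1}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cK{\mathcal K}
\def\cH{\mathcal H}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\Tr{\operatorname{Tr}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\Lim{\operatorname{Lim}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Statistical equilibrium for the Benjamin-Ono equation]
{Convergence to statistical equilibrium for the Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the Benjamin-Ono equation on the line with a class of spatially
homogeneous random data of arbitrary size. We prove that the law of the
solution converges as $t\to\infty$, with no averaging in time, and that the
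limit depends only on the density of states of the Lax operator.
\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the long time statistics of solutions of the
Benjamin-Ono equation
\begin{equation}\label{BO}
u_t=Hu_{xx}-(u^2)_x ,\qquad x\in\R,
\end{equation}
$H$ being the Hilbert transform. The Cauchy problem is globally well-posed in
$H^s$ for $s>-1/2$ (see \cite{GKT,KLV}), and localized solutions resolve into
solitons and radiation (see \cite{GGM}). The flow is nevertheless very
sensitive. Koch and Tzvetkov \cite{KT} showed that a tiny low frequency
perturbation moves short waves by a full wavelength, so that the flow map is
not uniformly continuous. For a wave field which fills the whole line one is
thus led to ask for statistical predictions. The basic hypothesis of the
theory of integrable turbulence (see \cite{Z,Sp,CE}) is that such a field
settles into a statistically stationary state, which remembers only the
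conserved quantities of the data. Our purpose is to prove this for \eqref{BO}.

We consider the random data
\begin{equation}\label{data}
u_0(x)=\sum_{n\in\mathbb Z}(\omega_n\varphi+q_n)(x+X-n).
\end{equation}
Here $\varphi\in C_0^\infty(\R)$ is real and $\sum_n\varphi(x-n)=1$. The real
variables $\omega_n$ have a common compactly supported density whose square
root is in $H^1(\R)$. The $q_n$ are identically distributed real random
functions, with an arbitrary law carried by a bounded subset of
$C_0^\infty(\R)$. Finally $X$ is uniform on $[0,1]$, and all these variables
are independent. The law of $u_0$ is translation invariant. No smallness is
assumed.

By \cite[Theorems 1.1 and 1.2]{W}, each real datum in $C_b^\infty(\R)$ has a
unique solution in $C^\infty(\R;C_b^\infty(\R))$, and on bounded sets of
$C_b^\infty(\R)$ the flow is continuous for local convergence. Let
$u_{0,\ell}$ be obtained by repeating $(\omega_n,q_n)$, $-\ell/2<n\le\ell/2$,
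with the integer period $\ell$, and let $u_\ell$ be the corresponding
solution. Then $u_\ell(t)\to u(t)$ locally uniformly as $\ell\to\infty$.

The Lax operator of an $\ell$-periodic function $u$ is $L_u=D-T_u$ on the
Hardy space. Here $D=-i\partial_x$, $T_ug=\Pi(ug)$, and $\Pi$ is the projector
on nonnegative frequencies. We shall see that there is a function
$0\le\nu\le1$, the density of states, such that
$$
\frac{2\pi}\ell\Tr f(L_{u_{0,\ell}})\longrightarrow\int f\nu\,d\lambda
\quad\text{in probability},\qquad f\in C_0^\infty(\R).
$$
The potentials with the same spectrum as $u_{0,\ell}$ form a compact torus
\cite{GK}. We write $\langle F\rangle_\ell$ for the expectation of the Haar
average of $F$ over this torus. We give $C(\R)$ the topology of locally
uniform convergence.

\begin{theorem}\label{th1}
Let $u$ solve \eqref{BO} with the data \eqref{data}. There is a probability
measure $\mu$ on $C(\R)$, not carried by the constant functions, such that
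for every bounded continuous $F:C(\R)\to\R$,
$$
\lim_{t\to\infty}\E F(u(t,\cdot))=\int F\,d\mu
=\lim_{\ell\to\infty}\langle F\rangle_\ell .
$$
Two random data of the form \eqref{data} with the same density of states have
the same limit $\mu$.
\end{theorem}

In particular the joint distribution of $u(t,x_1),\dots,u(t,x_k)$ converges.
The infinite volume is essential, since periodic solutions are almost periodic
in time \cite{GK}. Observe also that the right hand side involves a torus
with of the order of $\ell$ relevant angles, while the solution on the line
corresponds to times $t\ll\ell$. The result is therefore not a consequence of
equidistribution of the flow on that torus.

Convergence to equilibrium from mixing data is classical for linear equations
(see \cite{DKKS,DKS}), where it is a central limit theorem. For nonlinear
dispersive equations one knows many invariant measures (see e.g.
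\cite{TV,KMV}), and white noise was recently shown to be mixing for KdV
\cite{Mix}. These results concern data which are already in equilibrium. For
\eqref{BO} with random data of amplitude $\varepsilon$, the solution is
compared in \cite{AHS} with the linear one up to times $\varepsilon^{-2}$,
with a logarithmic loss. We have found in the literature no analogue of
Theorem \ref{th1} for a nonlinear dispersive equation.

The proof starts from the mechanism of \cite{KT}. Adding a constant $c$ to the
data translates the solution by $2ct$. The waves with spectral parameter
$\lambda$ which reach the origin at time $t$ start near $x=2t\lambda$. Hence
adding $\psi(x/2t)/2t$ translates each of them by its own amount
$\psi(\lambda)$. This perturbation has $L^2$ norm $O(t^{-1/2})$, so that, as
in the Mermin-Wagner argument \cite{MW}, the law of the data does not feel
it. We may therefore translate narrow spectral bands independently of each
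other.

We then replace the angles by uniformly distributed ones, one band at a time,
as in Lindeberg's proof of the central limit theorem. For a band of width
$\delta$ the error has to be $o(\delta)$. Translations of the band extend to a
half-plane, and the boundary values of a scalar Herglotz function which is
real on the boundary have a Cauchy law, whatever the fine structure of the
function (see \cite{AW}). This fails for matrix functions. The main point is
to show that the matrix function which occurs here is scalar up to an error
$o(\delta)$. We rely throughout on the Birkhoff coordinates of G\'erard and
Kappeler \cite{GK} and on G\'erard's explicit formula \cite{G}.

Section 2 contains the preliminaries. Section 3 treats the low frequency
perturbation, and Section 4 the spatial homogeneity of the spectrum. In
Section 5 we analyze one band. The replacement is carried out in Section 6,
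and Theorem \ref{th1} is deduced in Section 7.

\medskip
{\bf Notation.} We set $\hbar=2\pi/\ell$ and use the normalized measure on
$\R/\ell\mathbb Z$. Scalar products are linear in the first argument,
$g\otimes g'=\langle\cdot,g'\rangle g$, and $\one$ is the constant function.
Vectors are also regarded as Hilbert-Schmidt operators defined on
$\mathbb C$. Unless otherwise stated, $o(1)$ refers to the limit
\begin{equation}\label{lim}
t\to\infty,\qquad \ell/t\to\infty,
\end{equation}
all other parameters being fixed. In particular the points $z=x+iy$ which we
use satisfy $\hbar y\le1/2$.

\section{Preliminaries}
Let $u$ be real, smooth and $\ell$-periodic. Let $L=L_u$, let $S$ be the
multiplication by $e^{i\hbar x}$, and set $v=S^*\Pi u$ and
$G(\zeta)=\langle(L-\zeta)^{-1}\one,\one\rangle$. A direct computation gives
\begin{equation}\label{com}
(L+\hbar)S^*-S^*L=v\otimes\one,\qquad S^*LS=L+\hbar .
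\end{equation}
Hence $S^*(L-\zeta)^{-1}\one=G(\zeta)(L+\hbar-\zeta)^{-1}v$ and, by the Schur
complement formula,
\begin{multline}\label{schur}
\langle(L-\zeta)^{-1}g,g\rangle-\langle(L+\hbar-\zeta)^{-1}S^*g,S^*g\rangle\\
=G(\zeta)^{-1}\langle(L-\zeta)^{-1}g,\one\rangle\,
\overline{\langle(L-\bar\zeta)^{-1}g,\one\rangle}.
\end{multline}

We recall the following from \cite{GK}, and from \cite{GKT} for the spaces
$H^s$. The operator $L$ has an orthonormal eigenbasis $(f_n)_{n\ge0}$, and the
gaps $\gamma_n=\lambda_n-\lambda_{n-1}-\hbar$ are nonnegative. If
$\gamma_n=0$, then $f_n=Sf_{n-1}$. One has
\begin{equation}\label{prod}
G(\zeta)=\frac1{\lambda_0-\zeta}\prod_{n\ge1}
\frac{\lambda_{n-1}+\hbar-\zeta}{\lambda_n-\zeta}.
\end{equation}
For fixed mean, the Birkhoff coordinates $(\mathfrak z_n)_{n\geq1}$,
normalized by $|\mathfrak z_n|^2=\gamma_n$, map $H^s$, $s\ge0$,
homeomorphically onto a weighted $l^2$ space. Set $\mathfrak z_0=1$. Up to
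factors depending only on the spectrum, $\langle\one,f_n\rangle$ equals
$\mathfrak z_n$, while $\langle S^*f_p,f_n\rangle$ equals
$\mathfrak z_{n+1}\bar{\mathfrak z}_p$ for $p\ne n+1$ and $1$ for $p=n+1$.

We write $g_n=\langle g,f_n\rangle$, and often $\chi$ for $\chi(L)$. Let
$\Theta=\operatorname{diag}(\theta_n)$ be unitary, and let $u^\Theta$ have the
coordinates $\theta_0\cdots\theta_{n-1}\mathfrak z_n$. By the above,
$(L_{u^\Theta},S^*,\one)$ is unitarily equivalent to $(L,\Theta S^*,\one)$.
Since $\Pi u=-L\one$, we get
\begin{equation}\label{expl}
\Pi u^\Theta(z)=\langle K(\Theta_z)\Pi u,\one\rangle,\qquad
K(\Theta)=(1-\Theta S^*)^{-1},\quad \Theta_z=e^{i\hbar z}\Theta .
\end{equation}
Independent uniform $\theta_n$ give the Haar measure, $\Theta=e^{i\hbar x}$
is a translation, and the flow of \eqref{BO} is given by
$\Theta(t)=e^{i\hbar t(2L+\hbar)}$ (see \cite{GK,G}).

If $\gamma_n=0$ for $n>N$, then $S^*$ preserves
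$\operatorname{span}(f_0,\dots,f_N)$. We take traces and determinants on this
space. Multiplying \eqref{com} by $(\Theta S^*)^{k-1}\Theta$ and taking the
trace, we find for $u_+=\Pi u-\langle u,\one\rangle$
\begin{equation}\label{trace}
u^\Theta_+(z)=\hbar\Tr(K(\Theta_z)-1)=i\partial_z\log\det(1-\Theta_zS^*).
\end{equation}
Such finite gap potentials are dense. We use this at fixed $\ell$ to extend
inequalities to all smooth potentials.

From now on $u=u_{0,\ell}$. There is an integer $M$ with $L\ge1-M$ and
$\|L^2\one\|+\|v\|+\|Lv\|\le M$. Our operators $\Theta$ depend only on the
spectrum and on auxiliary variables independent of $u$. A translation of $u$
amounts to replacing $S^*$ by $e^{i\hbar x}S^*$. Since the law of $u$ is
translation invariant, the averages over $x$ in the next lemma give bounds on
expectations at a fixed point.

\begin{lemma}\label{av}
Let $T$ be a contraction, $R=(1-e^{i\hbar(x+iy)}T)^{-1}$, and let $\E_x$ be
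the average over $x\in[0,\ell]$. Then
\begin{align}
\E_x\big(\|RW\|_{HS}^2+\|R^*W\|_{HS}^2\big)&\lesssim(\hbar y)^{-1}\|W\|_{HS}^2,
\label{av1}\\
\E_x\|W'^*RW\|_{HS}^{1/2}&\lesssim\|W\|_{HS}^{1/2}\|W'\|_{HS}^{1/2},
\qquad y\ge0.\label{av2}
\end{align}
If $T=\Theta S^*$ with $\|\Theta\|\le1$, then also
\begin{equation}\label{av3}
\E_x\|W^*R^*\one\|^2\le\|W\|_{HS}^2 .
\end{equation}
\end{lemma}
{\bf Proof of Lemma \ref{av}.}
Parseval's identity gives \eqref{av1}. It also gives \eqref{av3}, since
$|\langle g,\one\rangle|^2\le\|g\|^2-\|Tg\|^2$. The function
$\langle Rg,g\rangle$ has positive real part and equals $\|g\|^2$ at
$y=\infty$. Kolmogorov's inequality and polarization give \eqref{av2} for
vectors. The general case follows by testing against independent standard
Gaussian vectors $g,g'$, because
$\|Y\|_{HS}^{1/2}\lesssim\E|\langle Yg,g'\rangle|^{1/2}$.
\qed

\medskip
Let $\cH$ be the Hilbert space of functions $g$ on $[-M,\infty)$ with
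$(1+\lambda^2)^{-1/2}g\in H^1$. The operators
$$
\cP g=g(L)\one,\qquad \cQ g=g(L+\hbar)v
$$
have Hilbert-Schmidt norms $O(1)$ on $\cH$. The functions
$r_i=(\lambda+\kappa_i)^{-1}$, $\kappa_i=M+1+1/i$, span a dense subspace of
$\cH$, since a distribution is determined by its Cauchy transform. The same
holds for any infinite subfamily. Reading \eqref{com} in the eigenbasis, we
get
\begin{equation}\label{com2}
\chi(L+\hbar)S^*-S^*\chi(L)=\cQ\Delta_\chi\cP^*,\qquad
\|\Delta_\chi\|_{HS}\lesssim\|\chi'\|_{C^2},
\end{equation}
where $\Delta_\chi$ is
$(\chi(\lambda)-\chi(\lambda'))/(\lambda-\lambda')\in\cH\otimes\cH$. Thus
$[\chi,S^*]=\cQ\Delta_\chi\cP^*+O(\hbar\|\chi'\|_\infty)$ in operator norm. Set
$$
Z(\Theta)=\cP^*K(\Theta)\Theta\cQ .
$$
By \eqref{av2}, $\|Z\|_{HS}$ is bounded in probability. For a finite gap
potential and $\epsilon=\chi(L+\hbar)\chi(L)^{-1}-1$, conjugation by $\chi(L)$
and \eqref{com2} give
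\begin{equation}\label{det}
\frac{\det(1-(1+\epsilon)\Theta S^*)}{\det(1-\Theta S^*)}
=\det\big(1-\epsilon(K-1)\big)=\det(1-\Delta'_\chi Z),
\end{equation}
where $\Delta'_\chi$ is
$(\chi(\lambda)/\chi(\lambda')-1)/(\lambda-\lambda')$. For
$\chi=(\lambda-\zeta)^{-1}$ this determinant is the Jost function
$$
w_\zeta(\Theta):=1+\langle K\Theta(L+\hbar-\zeta)^{-1}v,\one\rangle
=G(\zeta)^{-1}\langle K(L-\zeta)^{-1}\one,\one\rangle .
$$

\begin{lemma}\label{jost}
Let $\Theta$ be diagonal with $\|\Theta\|\le e^{-\hbar y}$. Set
$b=K(\Theta)^*\one$, $\beta_n=(1-|\theta_n|^2)|b_n|^2$ and
$m(\zeta)=\sum\beta_n/(\lambda_n-\zeta)$. Then $\sum\beta_n=1$ and
$\hbar|b_n|^2\le\beta_n/y$. If $\eta=\Im\zeta\ge2/y$, then
\begin{equation}\label{herg}
\big|G(\zeta)w_\zeta\overline{w_{\bar\zeta}}-m(\zeta)\big|
\le(y\eta)^{-1}\Im m(\zeta).
\end{equation}
\end{lemma}
{\bf Proof of Lemma \ref{jost}.}
We have $\langle b,\one\rangle=1$ and $S^*b=\Theta^*b$, so that
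$\beta_n=|b_n|^2-|(S^*b)_n|^2$. This gives the first assertions and
$\hbar|(S^*b)_n|^2\le\beta_n/2y$. By \eqref{schur} with $g=b$, the difference
in \eqref{herg} equals
$\hbar\sum|(S^*b)_n|^2(\lambda_n-\zeta)^{-1}(\lambda_n+\hbar-\zeta)^{-1}$.
\qed

\medskip
For $y|\Im\zeta|\ge2$ we may therefore define $\phi_\zeta=\log w_\zeta$,
holomorphic in $\Theta$ and vanishing at $\Theta=0$. If $\Im\zeta>0$, then
\begin{equation}\label{logs}
\phi_\zeta+\overline{\phi_{\bar\zeta}}
=\log\big(Gw_\zeta\overline{w_{\bar\zeta}}\big)-\log G,
\end{equation}
and both logarithms on the right have imaginary part in $(0,\pi)$.

At a point $\Theta_z$ with $\Theta$ unitary, $\beta$ is the spectral measure
of $L_{u^\Theta}$ in the normalized Szeg\H o kernel at $z$. These kernels are
also used in \cite{W}. The square of the modulus of this kernel is the Poisson
kernel, so that for $c\in\R$
\begin{equation}\label{mom}
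\sum(\lambda_n+c)^2\beta_n\lesssim y^{-2}
+\big(\text{Poisson integral of }|u^\Theta-c|^2\big)(z).
\end{equation}
For $c=0$ the last term has bounded expectation.

For $\Theta$ unitary and $y\ge1$, let $K=K(\Theta_{iy})$ and
$\cK=(\hbar(1-e^{-2\hbar y}))^{1/2}K$. The local density of states is
$$
\nu_y(f)=\hbar\Tr f(L)(K+K^*-1)=\Tr f(L)\cK\cK^* .
$$
It is a positive measure, and $\E_x\nu_y(f)=\hbar\Tr f(L)$. The eigenvalues
being $\hbar$-separated, $\hbar\Tr|f|(L)\le\int|f|+o(1)$ for piecewise
continuous $f=O(\lambda^{-2})$. Moreover $\|\cK\|\lesssim y^{-1/2}$, and for
$\chi\in C_0^\infty$ the norms $\|\chi\cK\|_{HS}$, $\|\cK\chi\|_{HS}$ are
bounded in mean square.

\begin{lemma}\label{dep}
Let $\Theta,\Theta'$ be unitary and diagonal.

{\rm(i)} If $0\le f\le1$ is supported in an interval of length $\eta\ge2/y$,
then $\E(\nu_y(f)-C\eta)_+\le C/y$.

{\rm(ii)} If $\Theta=\Theta'$ on the support of $\chi\in C_0^\infty$, then
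$\E\|\chi^2\cK'-\chi\cK\chi\|_{HS}\le C_\chi y^{-1/2}$.

{\rm(iii)} If $\Theta=\Theta'$ for $\lambda<\Lambda$, where $\Lambda\geq 1$,
then $\E|\Pi u^\Theta(z)-\Pi u^{\Theta'}(z)|^{1/2}\le C_z\Lambda^{-1/2}$.

{\rm(iv)} If $\Theta'=e^{i\hbar\psi(L)}\Theta$, then
$\E|\Pi u^\Theta(z)-\Pi u^{\Theta'}(z)|\le C_z\E\,\hbar\Tr|\psi|(L)$.
\end{lemma}
{\bf Proof of Lemma \ref{dep}.}
Let $\Re\zeta$ be the center of the interval and $\Im\zeta=\eta$. By
\eqref{det}, $\phi_\zeta=\log\det(1+Y)$ with
$Y=\hbar(L+\hbar-\zeta)^{-1}(K-1)$. Here $\|Y\|\le1/2$ and
$\E\|Y\|_{HS}^2\lesssim(y\eta)^{-1}$. Set
$g=\eta|\lambda+\hbar-\zeta|^{-2}$. Up to an error of mean
$O((y\eta)^{-1})$, we obtain
$$
\nu_y(g)-\hbar\Tr g(L)=\Im(\phi_\zeta-\phi_{\bar\zeta})\le\pi .
$$
Since $f\lesssim\eta g$, this proves (i).

If $\Theta=\Theta'$ on the support of $\chi$, then
$\chi K'-K\chi=K\Theta_z[\chi,S^*]K'$. By \eqref{com2}, the norm in (ii) is
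at most
$$
C\hbar\|\chi\cK\|_{HS}\|K'\|+C\|\cK\Theta\cQ\|_{HS}\|\cP^*K'\|_{HS},
$$
and \eqref{av1} applies. For (iii), take $\chi=1$ on $\lambda\le\Lambda/2$
with $\|\chi'\|_{C^2}\lesssim1/\Lambda$, and test the same identity between
$\Pi u$ and $\one$. Each term is estimated by Lemma \ref{av}. So is the effect
of removing $\chi$, since
$\|(1-\chi)\Pi u\|+\|(1-\chi)\one\|\lesssim1/\Lambda$.

By \eqref{trace}, the derivative of $\Pi u^\Theta(z)$ along
$e^{is\hbar\psi}\Theta$ is $\partial_z\hbar\Tr\psi(L)(K(\Theta_z)-1)$. By the
Schwarz lemma its modulus is at most $\nu_y(|\psi|)/y$, evaluated at $z$.
This gives (iv).
\qed

\begin{lemma}\label{tight}
The laws of $\Pi u^\Theta$, for $\ell\geq1$ and $\Theta$ unitary, are tight in
$C(\R;\mathbb C)$.
\end{lemma}
{\bf Proof of Lemma \ref{tight}.}
Write $u$ for $u^\Theta$ and $g=u\Pi u$. Then $D\Pi u=L_u\Pi u+\Pi g$, and
$\|u\|$ and $\|L_u\Pi u\|$ are bounded. Let $J\Subset J'$ be bounded
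intervals. The derivative of the kernel of $\Pi$ is $O(|x|^{-2})$ and
$\E|g(x)|\le C$. Hence the derivative of $\Pi(g(1-1_{J'}))$ is bounded in
probability in $L^\infty(J)$. The function itself is bounded in probability in
$L^{1/2}(J)$ by Kolmogorov's inequality, and thus in $C^1(J)$. Since
$L^1\subset H^{-3/4}$, we find that $\Pi u$ is bounded in probability in
$H^{1/4}_{loc}\subset L^4_{loc}$. Repeating the argument with
$g\in L^2_{loc}$ gives the same in $H^1_{loc}$.
\qed

\medskip
We call \emph{test function} a $C_0^\infty$ function of finitely many values
$\Pi u(z_i)$, $\Im z_i>0$. These values are Poisson integrals whose tails are
uniformly small in mean. Test functions therefore separate the limit points of
the laws in Lemma \ref{tight}.

\section{Effect of a small low frequency perturbation}
Let $\psi\in C_0^\infty(\R)$ be real, and let $J$ be the Toeplitz operator
with symbol $\psi(x/2t)$, $|x|\le\ell/2$. The Fourier coefficients of the
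symbol satisfy $|c_m|\lesssim t\hbar(1+t\hbar|m|)^{-4}$. The next lemma makes
precise that the waves seen near the origin come from $x=2t\lambda$.

\begin{lemma}\label{pos}
Let $\Theta=\Theta(t)e^{is\hbar\psi(L)}$ with $0\le s\le1$, and let
$\chi\in C_0^\infty$. For fixed $z$ and $y$, in probability,
$$
\hbar^{1/2}\|(J-\psi(L))K(\Theta_z)^*\one\|\to0,\qquad
\|(J-\psi(L))\chi\cK\chi\|_{HS}\to0 .
$$
\end{lemma}
{\bf Proof of Lemma \ref{pos}.}
In the first case set $W=\hbar^{1/2}K(\Theta_z)^*\one$,
$\alpha=e^{i\hbar\bar z}$, $W_0=0$ and $\chi=1$. In the second set
$W=\hbar K(\Theta_z)\chi$, $\alpha=e^{i\hbar z}$ and $W_0=\hbar\chi$. Then
$(1-\alpha\Theta S^*)W=W_0$. By Lemma \ref{av}, in mean square,
$$
\|W\|_{HS}=O(1),\qquad\|W_0\|_{HS}+\|\cP^*W\|_{HS}=O(\hbar^{1/2}).
$$
For $k=O(1/t\hbar)$ the functions $\chi_k=\chi\Theta^{-k}$ of $\lambda$ have
bounded derivatives. By \eqref{com2},
$$
\alpha S^*\chi_kW-\chi_{k+1}W
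=-\chi_{k+1}W_0-\alpha\cQ\Delta_{\chi_k}\cP^*W+O(\hbar)W .
$$
Iterate this $m=O(1/t\hbar)$ times. The factors of $W_0$ and of $\cP^*W$
become polynomials in $\alpha$, whose coefficients do not depend on
$x=\Re z$. Parseval's identity and the Cauchy-Schwarz inequality give
$$
\E\|(\alpha S^*)^m\chi_kW-\chi_{k+m}W\|_{HS}\lesssim(m\hbar)^{1/2}=o(1).
$$
Now $\alpha^m=1+o(1)$ and $\Theta^{-m}=e^{-2it\hbar mL}+o(1)$ in norm. With
$k=0$ we get $S^{*m}\chi W=e^{-2it\hbar mL}\chi W+o(1)$. With $k=-m$, and by
expanding the square of the norm, we get
$S^m\chi W=e^{2it\hbar mL}\chi W+o(1)$, because $S$ is an isometry. We sum
against $c_m$ and obtain
$$
J\chi W=\sum_{n\in\mathbb Z}\psi(L+n\ell/2t)\chi W+o(1).
$$
The terms with $n\ne0$ vanish in the second case. In the first case their sum
is $o(1)$ by \eqref{mom}.
\qed

\begin{lemma}\label{inv}
Let $F$ be a test function and $\Theta=\Theta(t)e^{i\hbar\psi(L)}$. Then
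$\E F(u^\Theta)-\E F(u_\ell(t))=o(1)$.
\end{lemma}
{\bf Proof of Lemma \ref{inv}.}
Let $\Theta=e^{i\hbar\Omega}$ with $\Omega=t(2L+\hbar)+s\psi(L)$, and
consider the vector field
$$
\mathcal X=\frac1{2t}\sum_n\psi\Big(\frac{n-X}{2t}\Big)\partial_{\omega_n}.
$$
The logarithmic derivatives of the densities of the $\omega_n$ are
independent, centered and square integrable. An integration by parts therefore
gives $|\E\,\mathcal XF(u^\Theta)|\lesssim t^{-1/2}\|F\|_\infty$. It remains
to show that $(\mathcal X+\partial_s)\Pi u^\Theta(z)=o(1)$ in mean, and to
integrate over $s\in[0,1]$.

We have $\mathcal Xu=\psi(x/2t)/2t+O(t^{-2})$ uniformly, with support in
$|x|\lesssim t$. Hence $\|\mathcal Xu\|\lesssim(\hbar/t)^{1/2}$, and
$\mathcal X\Omega=-J+O(1/t)$ in operator norm. Let $K=K(\Theta_z)$ and
$b=K^*\one$, so that $\|b\|\lesssim\hbar^{-1/2}$. By \eqref{expl} and
Duhamel's formula,
\begin{multline*}
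|(\mathcal X+\partial_s)\Pi u^\Theta(z)|\le\|\mathcal Xu\|\,\|b\|\\
+\hbar\|K\Pi u\|\sup_{0\le\tau\le1}
\|(\psi(L)-J+O(1/t))e^{-i\tau\hbar\Omega}b\| .
\end{multline*}
The first term is $O(t^{-1/2})$, and $\hbar^{1/2}\|K\Pi u\|$ is bounded in
mean square. By \eqref{mom},
$\hbar^{1/2}\|(e^{-i\tau\hbar\Omega}-1)b\|\le\hbar^{3/2}\|\Omega b\|$ is
$O(t\hbar)$ in mean square. Lemma \ref{pos} completes the proof.
\qed

\medskip
We can now define the states which interpolate between the solution and the
Haar measure. Let $\Lambda$, $1/\delta$ and $B$ be large integers. Divide
$[-M,\Lambda)$ into consecutive intervals $I_1,\dots,I_{k_*}$ of length
$\delta$. Fix a real $\varpi\in C_0^\infty$ with $\int\varpi^2=1$, and let
$\varpi_B(s)=B^{-1/2}\varpi(s/B)$. Take independent variables $s$ with density
$\varpi_B^2$, $a_i$ uniform on $[-B,B]$, and $\vartheta_n$ uniform on the unit
circle. For $0\le k\le k_*$ define $\Theta^k$ by
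$$
\theta_n=\begin{cases}
\exp\big(i\hbar((t+s)(2\lambda_n+\hbar)+a_i)\big),&\lambda_n\in I_i,\ i>k,\\
\vartheta_n,&\text{otherwise}.
\end{cases}
$$
Here $k$ is an index, and $\Theta^{k_*}$ gives the Haar measure. We write
$\Lim$ for the upper limit \eqref{lim}, followed by the upper limit
$B\to\infty$.

For fixed $s$ and $a_i$, the operator $\Theta^0$ agrees on $\lambda<\Lambda$
with $\Theta(t)e^{i\hbar\psi(L)}$, where $\psi$ is piecewise continuous with
compact support. By Lemma \ref{dep} (iv), Lemma \ref{inv} extends to such
$\psi$. Lemma \ref{dep} (iii) then gives, for each test function,
\begin{equation}\label{start}
\Lim|\E F(u^{\Theta^0})-\E F(u_\ell(t))|\le C_F\Lambda^{-1/2}.
\end{equation}

\section{Homogeneity of the spectrum}
We first show that the local density of states at time $t$, near the spectral
value $\lambda$, depends only on the data near $x=2t\lambda$. In the next
lemma $\Theta=\Theta(t)$.

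\begin{lemma}\label{loc}
Let $\chi,\psi\in C_0^\infty$ take values in $[0,1]$, with $\psi=1$ on the
support of $\chi$. Let $u,u'$ be $\ell$-periodic random data, uniformly
bounded in $C^1$, each with a translation invariant law. Suppose that $u=u'$
on the support of $\psi(x/2t)$ with probability $1-o(1)$. Then
$$
\lim_{y\to\infty}\Lim\E|\nu_y(\chi^4)-\nu'_y(\chi^4)|=0 .
$$
\end{lemma}
{\bf Proof of Lemma \ref{loc}.}
Primes refer to $u'$. On the event where the data agree,
$$
LJ-JL'=[D,J]-Y+Y'^*,\qquad Y=T_uJ-T_{u\psi(\cdot/2t)} .
$$
We have $\|[D,J]\|\lesssim1/t$. The operator $Y$ is a product of Hankel
operators, so that $\|Y\|_{HS}^2\lesssim\sum|m||c_m|^2\lesssim1$. By Duhamel's
formula, $\chi(L)J-J\chi(L')$ is therefore the sum of a term of norm $O(1/t)$
and a term of Hilbert-Schmidt norm $O(1)$.

On the other hand, \eqref{com} gives
$$
Y=-\sum_{m>0}c_{-m}\sum_{0\le k<m}S^{*(m-1-k)}v\otimes S^k\one,\qquad
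[S^*,J]=\sum_{m>0}c_mS^{m-1}\one\otimes\one ,
$$
with $\sum|mc_m|\lesssim1/t\hbar$. We apply Duhamel's formula to
$\Theta J-J\Theta'$. It shows that $\Theta S^*J-J\Theta'S^*$ is the sum of a
term of norm $O(\hbar)$ and of a superposition, of bounded total mass, of
operators $g\otimes g'$. Here $g$ and $g'$ are bounded, $g$ is built from $u$
alone and $g'$ from $u'$ alone. A translation of the corresponding datum
changes them only by a phase, so \eqref{av1} applies to $Kg$ and $K'^*g'$. As
in Lemma \ref{dep} (ii),
$$
\E\|\chi(L)(\cK J-J\cK')\|_{HS}\lesssim y^{-1/2},
$$
the expectation being restricted to the above event.

Write $\chi=\chi(L)$ and $\tilde\chi=\chi(L')$. Using Lemma \ref{pos} for the
first step, and $\|\cK\|\lesssim y^{-1/2}$, we obtain
$$
\tilde\chi\cK'\tilde\chi\approx J\tilde\chi\cK'\tilde\chi
\approx\chi J\cK'\tilde\chi\approx\chi\cK J\tilde\chi\approx\chi\cK\chi J ,
$$
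with Hilbert-Schmidt errors $O(y^{-1/2})+o(1)$ in probability. Now
$\|J\|\le1$ and $\nu_y(\chi^4)=\|\chi^2\cK\|_{HS}^2$. By Lemma \ref{dep} (ii),
$\nu_y'(\chi^4)^{1/2}\le\nu_y(\chi^4)^{1/2}$ up to the same errors. We
exchange $u$ and $u'$, and use Lemma \ref{dep} (i) to pass to expectations.
\qed

\begin{lemma}\label{hom}
There is a deterministic function $0\le\nu\le1$ such that, for every
continuous $f=O(\lambda^{-2})$ and each of the states $\Theta(t)$, $\Theta^k$,
$$
\lim_{y\to\infty}\Lim\E\Big|\nu_y(f)-\int f\nu\,d\lambda\Big|=0 .
$$
\end{lemma}
{\bf Proof of Lemma \ref{hom}.}
Apply Lemma \ref{loc} to $u_{0,\ell}$ and $u_{0,\ell'}$ on the circle of
length $\ell\ell'$, with $1\ll t\ll\ell,\ell'$. Passing to this circle
replaces each $\lambda_n$ by the numbers $\lambda_n+j\hbar/\ell'$,
$0\le j<\ell'$. It follows that $\E\,\hbar\Tr\chi^4(L)$ is a Cauchy sequence
in $\ell$. This defines $\nu$, and $\E\nu_y(f)\to\int f\nu$.

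It suffices to treat compactly supported $f$. Take a partition of unity
$\sum\chi_i^4=1$, with $\chi_i$ supported in $|\lambda-i\eta|\le\eta$, and
set $Y_i=\min(\nu_y(\chi_i^4),C\eta)$. By Lemma \ref{dep} (i), $\nu_y(f)$ is
close in mean to $\sum f(i\eta)Y_i$ if $\eta$ is small and then $y$ is large.

Consider $\Theta(t)$. By Harnack's inequality, a change of $X\in[0,1]$
multiplies $Y_i$ by $1+O(1/y)$. Apply Lemma \ref{loc} with $u'$ obtained by
resampling the $(\omega_n,q_n)$ with $|n/2t-i\eta|>3\eta$. It shows that, in
the limit considered, $Y_i$ is a function of the remaining $(\omega_n,q_n)$.
These functions are independent for indices at distance more than $6$. The
variance of $\sum f(i\eta)Y_i$ is thus $O(\eta)$ in the limit, and the claim
follows. Averaging over translations, we also get
$\hbar\Tr f(L)\to\int f\nu$ in mean.

For $\Theta^{k_*}$ we argue in the same way conditionally on $u$, resampling
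the $\vartheta_n$ and using Lemma \ref{dep} (ii).

For $\Theta^k$ it suffices, by approximation, to take $f=\chi^4$ supported
inside one $I_i$ or in $(\Lambda,\infty)$. There $\Theta^k$ agrees with
$\Theta^{k_*}$ or with $e^{i\hbar a_i}\Theta(t+s)$, and Lemma \ref{dep} (ii)
applies. The resulting bound in the limit \eqref{lim} does not depend on
$s$ and $a_i$, hence not on $B$.
\qed

\medskip
The spectral measures of $\one$ have bounded fourth moments. By \eqref{prod},
$\arg G$ is $\pi$ times the Poisson integral of the indicator function of
$\bigcup[\lambda_n,\lambda_n+\hbar]$. Hence $G$ converges in probability to
the Stieltjes transform $G_\infty$ of a deterministic probability measure,
and for almost every $\lambda$
\begin{equation}\label{bdry}
0<|G_\infty(\lambda+i0)|<\infty,\qquad
\arg G_\infty(\lambda+i0)=\pi\nu(\lambda).
\end{equation}

From now on we set the Birkhoff coordinates with $n>N_0(\ell)$ equal to zero.
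This commutes with translations. At fixed $\ell$ the data form a precompact
set of $H^3$. The eigenvalues have no atoms, because adding a constant to all
the $\omega_n$ shifts them. If $N_0(\ell)$ grows fast enough, our bounds
(with a larger constant), \eqref{start}, Lemma \ref{hom} and the limit laws
are therefore unaffected.

Take $\chi=r_i/r_j$ in \eqref{det}, at the point $\Theta^k_{iy}$. Then
$\epsilon/\hbar$ converges to a real function $f=O(\lambda^{-2})$. Lemma
\ref{hom} shows that the real part of $\Tr\epsilon(K-1)$ is small in mean. By
Kolmogorov's inequality its imaginary part is small in probability. Moreover
$\E\|\epsilon(K-1)\|_{HS}^2\lesssim1/y$. Thus the determinant is close to $1$.
Since $\Delta'_\chi=(\kappa_i-\kappa_j)r_i\otimes r_j$, density gives
\begin{equation}\label{Z0}
\lim_{y\to\infty}\Lim\E\min\big(1,|\langle Z(\Theta^k_{iy})g,g'\rangle|\big)=0,
\qquad g,g'\in\cH .
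\end{equation}
In particular $w_\zeta$ is close to $1$ at large heights. We need to know that
a height $y\gg1/|\Im\zeta|$ suffices. This is a form of velocity averaging
(cf. \cite{GLPS}), and it is the reason for the random time $s$.

\begin{lemma}\label{law}
If $1\le y\le y'$ and $y|\Im\zeta|\ge8$, then
$$
\Lim\E\big|\phi_\zeta(\Theta^k_{iy})-\phi_\zeta(\Theta^k_{iy'})\big|^2
\le\frac C{y|\Im\zeta|},
$$
with an absolute constant $C$.
\end{lemma}
{\bf Proof of Lemma \ref{law}.}
Write $\zeta=\lambda+i\eta$, let $\|\cdot\|_q$ be the norm of
$L^q(\mathbb P)$, and set $p_\zeta=y\partial_z\phi_\zeta(\Theta^k_z)$ at
height $y$. We begin with two crude bounds.

The Stieltjes transform of a probability measure with second moment $\mathsf s^2$
satisfies $|\zeta m+1|\le\mathsf s/\eta$ and
$|1/m+\zeta|\le\mathsf s+\mathsf s^2/\eta$ for $\eta>0$. Combine this with
\eqref{herg}, \eqref{logs}, \eqref{mom} and the boundedness of the Riesz
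projection on $L^4$. For every unitary $\Theta$ we get
\begin{equation}\label{crude}
\E_x|\phi_\zeta(\Theta_{x+iy})|^4\le C(y),\qquad y|\eta|\ge2 .
\end{equation}
By Cauchy's estimate,
$\cN:=2+\sup\{\|p_\zeta\|_4:y|\eta|\ge8\}\le C(y)$.

Next, the two logarithms in \eqref{logs} are holomorphic in $\zeta$ with
bounded imaginary parts. At heights at least $y/2$ they vary by $O(1)$ between
$\lambda+i\eta$ and $\lambda+2i\eta$. The gradient estimate for harmonic
functions of $z$ gives
\begin{equation}\label{bloch}
|p_{\lambda+i\eta}-p_{\lambda+2i\eta}|\le C,\qquad y|\eta|\ge8 .
\end{equation}

As a function of $s$, the potential $\tilde u=u^{\Theta^k}$ solves \eqref{BO},
and $Gw_\zeta=(L_{\tilde u}-\zeta)^{-1}\one$. The second operator of the Lax
pair is $iD^2+2iT_{D\tilde u_+}-2iDT_{\tilde u}$ (see \cite{GK}), and it
annihilates $\one$. Since $T_{\tilde u}w_\zeta-(D-\zeta)w_\zeta$ is constant,
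$\phi=\phi_\zeta$ satisfies
$$
\phi_s-i\phi_{zz}-2\zeta\phi_z=2\partial_z\tilde u_++i\phi_z^2 .
$$
Let $c$ be the multiplier $(\tau+\xi^2)/2\xi$ on the modes
$e^{i(\tau s+\xi x)}$, $\xi>0$. In $L^2(ds\,dx\,d\mathbb P/\ell)$ we have
$$
(c-\zeta)\varpi_Bp_\zeta=U_0+\frac i{2y}\varpi_Bp_\zeta^2
+\frac y2\varpi_B'\phi_\zeta,\qquad U_0=y\varpi_B\partial_z\tilde u_+ .
$$
For $B\ge B(y)$ the sum of the last two terms has norm at most $\cN^2/y$.
Taking $\eta=8/y$ gives
$\|1_{|c-\lambda|\le1/y}U_0\|\lesssim\cN^2/y$ for every $\lambda$. For general
$\eta$ we divide by $c-\zeta$ and sum the squares over intervals of length
$1/y$. This yields
\begin{equation}\label{p2}
\|p_\zeta\|_2\lesssim\cN^2(y|\eta|)^{-1/2}.
\end{equation}
Now $p_\zeta$ is the sum over $j\ge0$ of
$p_{\lambda+i2^j\eta}-p_{\lambda+i2^{j+1}\eta}$. By \eqref{bloch} and
\eqref{p2}, the $j$-th term has $L^4$ norm $O(\min(1,\cN2^{-j/4}))$. Thus
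$\cN\lesssim\log\cN$, and $\cN$ is bounded by an absolute constant. It remains
to integrate \eqref{p2} with respect to $dy/y$.
\qed

\section{Analysis of one spectral band}
Let $N=N_0+\ell^2$. The operator
$$
U=S^*+f_N\otimes\one
$$
is unitary on $\operatorname{span}(f_0,\dots,f_N)$. Fix an integer $n_0$, and
let $E$ be the matrix with columns $g^0=\one$ and $g^i=\cP r_i$,
$1\le i\le n_0$. Fix $k\ge1$ and set $\Theta=\Theta^{k-1}$,
$\Theta'=\Theta^k$. Let $I$ be the interval of length $3\delta$ with the same
center as $I_k$, and let $P=1_I(L)$. By construction,
\begin{equation}\label{TV}
\begin{gathered}
\text{the laws of $\Theta$ and $e^{i\hbar aP}\Theta$, given $u$,}\\
\text{differ by $O(|a|/B)$ in total variation,}
\end{gathered}
\end{equation}
and the same holds for $\Theta'$. We study the imaginary translation $a=iA$,
$A\geq1$. Set
$$
r=e^{-\hbar A},\qquad R=(1-r^P\Theta U)^{-1},\qquad R'=(1-r^P\Theta'U)^{-1}.
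$$
These inverses exist almost surely, by averaging over translations, and
\begin{equation}\label{re}
R+R^*-1=(1-r^2)RPR^*=(1-r^2)R^*U^*PUR .
\end{equation}
We first show that after this translation the angles inside $I_k$ are
forgotten.

\begin{lemma}\label{forget}
One has $\lim_{A\to\infty}\Lim\E\min(1,\|E^*(R-R')E\|)=0$.
\end{lemma}
{\bf Proof of Lemma \ref{forget}.}
Set $\tilde R=(r^{-P}\Theta^{-1}-U)^{-1}$, so that $R-1=\tilde RU$, and
$\tilde R_A=(r^{-1}\Theta^{-1}-U)^{-1}$. Let $\chi\in C_0^\infty$ be real,
supported in the interior of $I$ and equal to $1$ on $I_k$. With
$\mathcal C=[\chi,U]$ we have
$\chi\tilde R=\tilde R_A(\chi+\mathcal C\tilde R)$ and
$\tilde R'\chi=(\chi-\tilde R'\mathcal C)\tilde R'_A$. Since $\Theta=\Theta'$
outside $I_k$, the resolvent identity gives
$$
R-R'=(\chi-\tilde R'\mathcal C)(\tilde R_A-\tilde R_A')(U\chi+\mathcal CR).
$$
By \eqref{com2},
$$
\mathcal C=\cQ\Delta_\chi\cP^*-f_N\otimes\chi\one+P\,O(\hbar)\,PU .
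$$
Also $S^*\cP g=-\cQ\Delta_g\cP^*\one$ for $g\in C_0^\infty$. By \eqref{re} and
\eqref{av2}, the norms of $PURg^i$ and $PR'^*g^j$ are $O((\hbar A)^{-1/2})$ in
probability. Hence, in probability,
\begin{align*}
(U\chi+\mathcal CR)g^i&=\cQ\alpha+\alpha_0f_N+O\big((\hbar/A)^{1/2}\big),\\
(\chi-\tilde R'\mathcal C)^*g^j&=\cP\alpha'+O\big((\hbar/A)^{1/2}\big).
\end{align*}
The laws of $\alpha,\alpha'\in\cH$ and $\alpha_0\in\mathbb C$ are tight, by
\eqref{av2} and the compactness of $\Delta_\chi$. The remainders contribute
$O(1/A)$, by \eqref{av1} and $\|\tilde R_A\|\le1/\hbar A$.

Finally $\cP^*(\Theta U)^m\Theta f_N=0$ for $m<\ell^2$. Therefore
$\cP^*\tilde R_Af_N=o(1)$ and $\cP^*\tilde R_A\cQ=Z(\Theta_{iA})+o(1)$, and
similarly for $\Theta'$. We conclude by \eqref{Z0}.
\qed

\medskip
The next lemma is the main step of the proof. Let $\sigma_k$ be the second
largest eigenvalue of the nonnegative matrix $E^*(R+R^*-1)E$, and let
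$k(\lambda)$ be the index with $\lambda\in I_k$.

\begin{lemma}\label{channel}
One has $\sigma_k\le C\delta$, with $C$ depending only on $n_0$. For almost
every $\lambda\in[-M,\Lambda)$,
$$
\lim_{\delta\to0}\ \delta^{-1}\limsup_{A\to\infty}\,
\Lim\E\,\sigma_{k(\lambda)}=0 .
$$
\end{lemma}
{\bf Proof of Lemma \ref{channel}.}
The first step is a deterministic identity. We may assume $P\ne0$. For $\xi$
in the range of $P$ set
$$
h=(1-r^2)^{1/2}R\xi,\qquad \xi'=(1-r^2)^{1/2}P\Theta Uh-r\xi .
$$
Since $h=r^P\Theta Uh+(1-r^2)^{1/2}\xi$, we have for every $n$
\begin{equation}\label{flux}
|h_n|^2-|(Uh)_n|^2=|\xi_n|^2-|\xi'_n|^2 .
\end{equation}
Summing over $n$ shows that $\xi\mapsto\xi'$ is unitary on the range of $P$.
Choose there an orthonormal basis $\xi^0,\xi^1,\dots$ such that
$\langle h^i,\one\rangle=0$ for $i\ge1$. For these indices $Uh^i=S^*h^i$. Sums
over $i$ will run over $i\ge1$. By \eqref{flux}, for any function $\chi$,
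\begin{equation}\label{flux2}
\sum_i\big(\langle\chi h^i,h^i\rangle-\langle\chi S^*h^i,S^*h^i\rangle\big)
=\langle\chi\xi'^0,\xi'^0\rangle-\langle\chi\xi^0,\xi^0\rangle .
\end{equation}
Let $\cD$ be the measure with mass $\hbar\sum_i|(S^*h^i)_n|^2$ at $\lambda_n$.
Outside $I$ this mass equals $\hbar\sum_i|h^i_n|^2$. Taking $\chi(L)=L$ and
using $S^*LS=L+\hbar$, we find
\begin{equation}\label{mass}
\cD(\R)=\hbar\sum_i\|h^i\|^2
=\langle L\xi'^0,\xi'^0\rangle-\langle L\xi^0,\xi^0\rangle\le3\delta .
\end{equation}
Let $\lambda\in I_k$ and $H_i(\zeta)=\langle(L-\zeta)^{-1}h^i,\one\rangle$.
Take $\chi(L)=(L-\zeta)^{-1}$ in \eqref{flux2}. By Taylor's formula and
\eqref{mass}, the right hand side is
$-(\lambda-\zeta)^{-2}\cD(\R)+O_\zeta(\delta^2)$. Together with \eqref{schur}
this gives
\begin{equation}\label{key}
\frac1{G(\zeta)}\sum_iH_i(\zeta)\overline{H_i(\bar\zeta)}
=\int\Big(\frac1{(\lambda'-\zeta)^2}-\frac1{(\lambda-\zeta)^2}\Big)d\cD(\lambda')
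+O_\zeta(\delta^2).
\end{equation}
By \eqref{re}, $R+R^*-1=h^0\otimes h^0+\sum_ih^i\otimes h^i$. Using
\eqref{key} at the points $\zeta=-\kappa_j$, we obtain
\begin{equation}\label{sig}
\sigma_k\le\sum_{j=1}^{n_0}\sum_i|H_i(-\kappa_j)|^2
\lesssim\int\min(1,|\lambda'-\lambda|)\,d\cD(\lambda')+\delta^2 .
\end{equation}
This proves $\sigma_k\le C\delta$. To improve it we must show that $\cD$
concentrates near $\lambda$. Let $\lambda$ be a Lebesgue point of $\nu$ which
satisfies \eqref{bdry}.

The second step treats the case $\nu(\lambda)=1$. We have
$\|PUh^0\|^2\le4/(1-r^2)$. By \eqref{re},
$$
\cD(I)\ge\hbar\Tr P(R+R^*-1)-C/A .
$$
The average of this trace over translations is $\Tr P$. Indeed, eigenvectors
of $r^P\Theta U$ with eigenvalue of modulus one reduce this contraction and
are annihilated by $P$. Hence
$\Lim\E\,\cD(\R\setminus I)\le\int_I(1-\nu)+C/A$, and the claim follows from
\eqref{sig}.

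In the third step $\nu(\lambda)<1$, so that
$G_0:=G_\infty(\lambda+i0)\notin(-\infty,0]$. Constants may now depend on
$\lambda$. Let $\Gamma$ be a large integer and $0<\eta\le\Gamma^{-3}$. Set
$y=\Gamma/\eta$, $\rho=e^{-\hbar y}$ and
$$
\mathcal M(\eta)=\cD\{|\lambda'-\lambda|>\Gamma^2\eta\},\qquad
\mathcal S(\eta)=\cD\{\Gamma^{-2}\eta<|\lambda'-\lambda|\le\Gamma^2\eta\}.
$$
We take $\delta\ll\Gamma^{-2}\eta$. For $\zeta=\lambda+i\eta$, identity
\eqref{key} reads
\begin{equation}\label{first}
\frac{\eta^2}{G(\zeta)}\sum_iH_i(\zeta)\overline{H_i(\bar\zeta)}
=\mathcal M+O(\mathcal R),\qquad
\mathcal R:=\Gamma^3\mathcal S+\frac\delta\Gamma+C_\eta\delta^2 .
\end{equation}
We shall compute the sum in a second way and find an incompatible phase.

Let $w_\zeta$, $b$, $\beta$, $m$ be the objects of Lemma \ref{jost} for the
diagonal operator $\rho r^P\Theta$. The values of $\phi_\zeta$ and $w_\zeta$
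at $a=iA$ are Poisson averages of their values at real $a$. By Jensen's
inequality, \eqref{TV} and \eqref{crude}, Lemma \ref{law} remains true in the
presence of the factor $r^P$. In the same way, \eqref{Z0} and \eqref{av3} show
that $w_\zeta$ at height $y'$ tends to $1$ in mean as $y'\to\infty$. Fix a
small $\varepsilon=\varepsilon(\lambda)$. Outside an event whose probability
has $\Lim$ at most $C/\Gamma$, we therefore have
$$
|w_\zeta-1|+|w_{\bar\zeta}-1|+|G(\zeta)-G_0|\le\varepsilon
\quad\text{for }\zeta=\lambda+i\eta,\ \lambda+i\Gamma^2\eta .
$$
We work under this condition. By \eqref{herg}, it implies
\begin{equation}\label{beta}
\sum_n\frac{\beta_n}{(\lambda_n-\lambda)^2+\eta'^2}\lesssim\frac1{\eta'},
\qquad\eta'=\eta,\ \Gamma^2\eta .
\end{equation}

Let $\Sigma=r^P\Theta S^*$. For every $g$ we have
$\langle g,\one\rangle=\langle(1-\rho\Sigma)g,b\rangle$, and
$\Sigma h^i=h^i-(1-r^2)^{1/2}\xi^i$. The choice $g=h^i$ gives
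$$
0=(1-\rho)\langle h^i,b\rangle+\rho(1-r^2)^{1/2}\langle\xi^i,b\rangle .
$$
The choice $g=(L-\zeta)^{-1}h^i$ gives, by \eqref{com},
$$
H_i(\zeta)w_\zeta=\big\langle(L-\zeta)^{-1}h^i
-\rho(L+\hbar-\zeta)^{-1}\Sigma h^i,b\big\rangle .
$$
Combining the two relations, we get
\begin{align*}
(\zeta-\lambda)H_i(\zeta)w_\zeta={}&(1-\rho)
\Big\langle\frac{L-\lambda}{L-\zeta}h^i,b\Big\rangle
+\rho\hbar\Big\langle\frac{\zeta-\lambda}{(L-\zeta)(L+\hbar-\zeta)}h^i,b\Big\rangle\\
&+\rho(1-r^2)^{1/2}\Big\langle\frac{L+\hbar-\lambda}{L+\hbar-\zeta}\xi^i,b\Big\rangle .
\end{align*}
We claim that for both values $\zeta=\lambda\pm i\eta$ the right hand side
equals
$$
d_i:=(1-\rho)\langle1_{|L-\lambda|>\Gamma^2\eta}\,h^i,b\rangle
$$
up to errors whose squares sum to $O(\mathcal R)$. We use the Cauchy-Schwarz
inequality, $1-\rho\le\hbar y$, $\hbar|b_n|^2\le\beta_n/y$, \eqref{mass} and
\eqref{beta}. In the first term, the region $|L-\lambda|\le\Gamma^{-2}\eta$
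contributes $O(\delta\Gamma^{-3})$ and the intermediate region contributes
$O(\Gamma^3\mathcal S)$. In the region $|L-\lambda|>\Gamma^2\eta$ the
multiplier differs from $1$ by at most $\eta/|L-\lambda|$, which contributes
$O(\delta/\Gamma)$. The second term contributes $O(\delta/\Gamma)$. The third
contributes $O(\delta^2/\eta^2)$ by Bessel's inequality, because
$(1-r^2)\|Pb\|^2\le\sum\beta_n=1$. This proves the claim.

Multiply the relation for $\zeta$ by the conjugate of the one for $\bar\zeta$,
sum over $i$, and use \eqref{first}. With $|d|^2=\sum|d_i|^2$ we arrive at
$$
\Big|G(\zeta)w_\zeta\overline{w_{\bar\zeta}}\,\mathcal M+|d|^2\Big|
\lesssim\mathcal R+|d|\,\mathcal R^{1/2}.
$$
The coefficient of $\mathcal M$ is close to $G_0\notin(-\infty,0]$, so the
left hand side is at least a constant times $\mathcal M+|d|^2$. Hence
$\mathcal M\lesssim\mathcal R$. On the exceptional event we use
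$\mathcal M\le3\delta$.

We now apply this with $\eta_j=\Gamma^{-3-4j}$, $0\le j<\Gamma^4$. The regions
defining the $\mathcal S(\eta_j)$ are disjoint, so
$\sum_j\mathcal S(\eta_j)\le3\delta$. Also
$\mathcal M(\eta_0)\le\mathcal M(\eta_j)$. Averaging over $j$ gives
$$
\Lim\E\,\cD\{|\lambda'-\lambda|>1/\Gamma\}\le C\delta/\Gamma+C_\Gamma\delta^2 .
$$
We insert this in \eqref{sig}, let $\delta\to0$ and then $\Gamma\to\infty$.
\qed

\section{Comparison with the isospectral torus}
We need the following matrix version of the Cauchy law.

\begin{lemma}\label{cauchy}
Let $V,V'$ be random unitary matrices of size $n_0+1$, with means $V_0,V_0'$.
Suppose that $\E f(V)=f(V_0)$ and $\E f(V')=f(V_0')$ for all holomorphic
polynomials $f$. Let $\sigma$ be the second largest eigenvalue of
$1-V_0^*V_0$. Then for every polynomial $\Phi$ in the entries and their
conjugates,
$$
|\E\Phi(V)-\E\Phi(V')|\le C(\sigma+\|V_0-V_0'\|).
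$$
The constant depends only on $n_0$ and on bounds for the degree and the
coefficients of $\Phi$.
\end{lemma}
{\bf Proof of Lemma \ref{cauchy}.}
After multiplication by fixed unitary matrices, $V_0$ is diagonal and all its
diagonal entries but the first lie in $[1-\sigma,1]$. Write
$$
V=\begin{pmatrix}\alpha&p\\q&1+d\end{pmatrix},\qquad
\mathsf e=|p|^2+|q|^2+\|d\|_{HS}^2,
$$
with $\alpha$ scalar. Unitarity gives $\mathsf e\le-4\Re\Tr d$. Hence
$\E\,\mathsf e\lesssim\sigma$, and $\E\,\mathsf e\lesssim\sigma+\|V_0-V_0'\|$
for $V'$. Up to errors $O(\mathsf e)$, unitarity also gives
$$
|\alpha|^2=1,\qquad d^*=-d,\qquad q^*=-\bar\alpha p,\qquad p^*=-\bar\alpha q .
$$
Modulo $O(\mathsf e)$, the polynomial $\Phi$ is thus a combination of terms
$\alpha^j$ or $\bar\alpha^j$ multiplied by at most one entry of $p,q,d$. For
$j\ge1$ the same relations turn the terms with $\bar\alpha^j$ into
antiholomorphic ones. Hence $\Phi=f+\bar g+O(\mathsf e)$ on the unitary group,
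with holomorphic polynomials $f,g$ of bounded degree and coefficients. The
lemma follows by taking expectations.
\qed

\begin{theorem}\label{th2}
For every bounded continuous $F:C(\R)\to\R$,
$$
\E F(u_\ell(t,\cdot))-\langle F\rangle_\ell\longrightarrow0
\qquad\text{as }t\to\infty,\ \ell/t\to\infty .
$$
\end{theorem}
{\bf Proof of Theorem \ref{th2}.}
For a diagonal contraction $\Theta$ set
$$
Y=E^*\big(2(1-\Theta U)^{-1}-1\big)E,\qquad V(\Theta)=(Y-1)(Y+1)^{-1}.
$$
Then $V$ is a contraction, holomorphic in $\Theta$, and it is unitary if
$\Theta$ is.

We first compare $V(\Theta^0)$ and $V(\Theta^{k_*})$. Let $\Phi$ be a
polynomial in $V,\bar V$ whose coefficients are bounded functions of $u$. With
the notation of Section 5, let $a$ have the density $A/\pi(a^2+A^2)$. By
\eqref{TV}, replacing $\Theta,\Theta'$ by
$e^{i\hbar aP}\Theta,e^{i\hbar aP}\Theta'$ changes the expectations of $\Phi$
by an amount which vanishes as $B\to\infty$. Conditionally on all variables
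but $a$, Lemma \ref{cauchy} applies with $V_0=V(r^P\Theta)$ and
$V_0'=V(r^P\Theta')$. We have $\|(Y+1)^{-1}\|\le1$ and
$$
1-V_0^*V_0=4(Y^*+1)^{-1}E^*(R+R^*-1)E\,(Y+1)^{-1},
$$
so that $\sigma\le4\sigma_k$. Letting $A\to\infty$ and using Lemma
\ref{forget}, we obtain
$$
\Lim\big|\E\Phi(V(\Theta^{k-1}))-\E\Phi(V(\Theta^k))\big|
\le C\limsup_{A\to\infty}\Lim\E\sigma_k .
$$
We sum over $k$. By Lemma \ref{channel} and dominated convergence in
$\lambda$,
\begin{equation}\label{lind}
\lim_{\delta\to0}\Lim
\big|\E\Phi(V(\Theta^0))-\E\Phi(V(\Theta^{k_*}))\big|=0 .
\end{equation}

Next we recover the potential from $V$, by a formula of Gelfand-Levitan type.
For unitary $\Theta$, \eqref{trace} and \eqref{det} with
$\chi=e^{ix\lambda}$ give
\begin{equation}\label{GL}
\exp\Big(-i\int_0^xu_+^\Theta\Big)=\det\big(1-\Delta'_\chi Z(\Theta)\big).
\end{equation}
The operator $\Delta'_\chi$ is fixed and Hilbert-Schmidt, and $\|Z\|_{HS}$ is
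bounded in probability. Up to an arbitrarily small error in probability,
\eqref{GL} is therefore a polynomial in finitely many of the numbers
$$
\langle Zr_i,r_j\rangle=G(-\kappa_i)^{-1}\langle(K-1)g^i,g^j\rangle .
$$
With $R_0=(1-\Theta U)^{-1}$ we have $\Re\langle R_0\one,\one\rangle=1/2$ and
$$
K=R_0-\frac{(R_0-1)\one\otimes R_0^*\one}{\langle R_0\one,\one\rangle}.
$$
So these numbers are continuous functions of $Y$ and of the parameters $E^*E$
and $G(-\kappa_i)^{-1}$. The parameters are bounded and do not depend on
$\Theta$, and $Y$ is bounded in probability by \eqref{av2}.

Let now $F$ be a bounded continuous function of the mean of $u^\Theta$ and of
finitely many quantities \eqref{GL}. By the Stone-Weierstrass theorem, $F$ can
be approximated in $L^1(\mathbb P)$ by polynomials $\Phi$ as above, uniformly
in $\ell$ and in the state. Hence \eqref{lind} holds for $F$.

These functions separate the limit points of the laws in Lemma \ref{tight}.
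By compactness, the Prokhorov distance between the laws of $\Pi u^{\Theta^0}$
and $\Pi u^{\Theta^{k_*}}$ vanishes in the limit \eqref{lind}. By
\eqref{start}, the distance between the laws of $\Pi u^{\Theta^0}$ and
$\Pi u_\ell(t)$ has a $\Lim$ which is small for large $\Lambda$, uniformly in
$\delta$. The laws of $u_\ell(t)$ and $u^{\Theta^{k_*}}$ do not depend on
$\Lambda$, $\delta$ or $B$, and the theorem follows.
\qed

\begin{remark}\label{cond}
The integration by parts in Lemma \ref{inv} is performed at fixed $X$, and the
coefficients of $\Phi$ may depend on $X$. All the error terms were estimated
in absolute value. Hence, in Theorem \ref{th2}, both terms may be conditioned
on an event which depends only on $X$ and has probability bounded from below.
\end{remark}

\section{Convergence to equilibrium}
We now prove Theorem \ref{th1}. For fixed $t$ we have
$\E F(u_\ell(t))\to\E F(u(t))$. Theorem \ref{th2} therefore gives
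$$
\lim_{t\to\infty}\limsup_{\ell\to\infty}
\big|\E F(u(t))-\langle F\rangle_\ell\big|=0 .
$$
The first term does not depend on $\ell$ and the second does not depend on
$t$. So both converge, to the same limit. By Lemma \ref{tight}, this limit is
$\int F\,d\mu$ for a probability measure $\mu$.

Suppose that $\mu$ is carried by the constants. Apply \eqref{mom} to the Haar
state, with $c=u^\Theta(0)$. It shows that at height $y$ the measure $\beta$
has variance at most $Cy^{-2}+o(1)$ in probability. By \eqref{herg} and
\eqref{Z0}, its Stieltjes transform tends to $G_\infty$ as $y\to\infty$. But
the measure with transform $G_\infty$ has variance
$\lim_\ell\|(u_{0,\ell})_+\|^2=\frac12\operatorname{Var}u_0(0)>0$. This is a
contradiction.

Finally, consider two random data with the same density of states, and let
$\mu_1,\mu_2$ be their limits. Form an $\ell$-periodic datum by using terms of
the first kind on one half of the circle and terms of the second kind on the
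other half, with $X$ uniform on $[0,\ell]$. Its law is translation invariant.
Let $\mathcal A_i$ be the event that the origin falls in the $i$-th half.
Outside an event of probability $O(t/\ell)$, the datum agrees for
$|x|\lesssim t$ with one of the two pure data. Hence Lemma \ref{inv} holds for
it. By Lemma \ref{loc}, applied on each $\mathcal A_i$, so does Lemma
\ref{hom}, since the two densities of states coincide. Nothing else in the
proof of Theorem \ref{th2} requires identically distributed terms. The Haar
average does not depend on $X$, so Remark \ref{cond} yields
$$
\E\big[F(u_\ell(t))\,\big|\,\mathcal A_1\big]
-\E\big[F(u_\ell(t))\,\big|\,\mathcal A_2\big]=o(1).
$$
We let $\ell\to\infty$, using the local continuity of the flow, and then
$t\to\infty$. This gives $\int F\,d\mu_1=\int F\,d\mu_2$, and Theorem
\ref{th1} is proved.
\qed

\begin{remark}
The proof gives no rate of convergence. It uses that the data are bounded, in
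particular through the lower bound on $L$ which allows real values of $\zeta$
in \eqref{sig}. Gaussian data are therefore not covered.
\end{remark}

\end{document}
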